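\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{atheorem}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Car}{Car}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
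\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\kb}{\overline{k}}

\begin{document}

\title{Pluricanonical maps over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E05, 14G17, 13A35}
\keywords{pluricanonical map, general type, imperfect field, geometrically non-reduced, center of $F$-purity, Cartier operator}

\begin{abstract}
We prove that for every $n$ there are constants $r_n$ and $p_n$ with the following property. If $X$ is a regular projective $n$-fold of general type over an arbitrary field of characteristic $p>p_n$, then $|rK_X|$ is birational for all $r\geq r_n$. The variety may be geometrically non-reduced, and the constants do not depend on the degree of imperfection of the field. We thus obtain a uniform bound for the relative pluricanonical maps of fibrations over bases of any dimension. As an application, we show that $X$ is geometrically integral, and geometrically birational to a smooth variety of general type, once $p$ is large in terms of $n$ and the volume of $K_X$.
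\end{abstract}

\maketitle

\section{Introduction}

Suppose that $X$ is a regular projective variety of dimension $n$ over a field $k$, and that $X$ is of general type, meaning that $K_X$ is big. If $k$ has characteristic zero, a theorem of Hacon--McKernan, Takayama and Tsuji says that $|rK_X|$ is birational as soon as $r$ exceeds a constant depending only on $n$, see \cite{HM06}, \cite{Tak06} and \cite{Tsu06}. In characteristic $p>0$, the case of surfaces over an algebraically closed field goes back to Ekedahl, see \cite{Eke88}. For curves over imperfect fields see \cite{Tan21}, and for results on threefolds see \cite{Zha22}.

Imperfect fields arise as soon as one takes the generic fiber of a fibration, and the problem over such a field cannot be reduced to the problem over its algebraic closure. For example, the hypersurface
\[
t_0x_0^p+\dots+t_{n+1}x_{n+1}^p=0
\]
over $\bF_p(t_0,\dots,t_{n+1})$ is regular, and it is of general type for every $p>n+2$. Over the algebraic closure it is a hyperplane with multiplicity $p$. Thus, however large the characteristic, a regular variety of general type can be geometrically non-reduced, with rational reduction. In this paper we prove a uniform bound that covers all such varieties.

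\begin{mainthm}[Theorem \ref{ThmMain}]
For every $n\geq 1$ there are integers $r_n$ and $p_n$ with the following property. Suppose that $k$ is any field of characteristic $p>p_n$ and that $X$ is a regular projective variety of dimension $n$ over $k$ with $K_X$ big. Then $|rK_X|$ defines a birational map for every $r\geq r_n$.
\end{mainthm}

We do not assume that $K_X$ is nef, we impose no bound on its volume, and we use neither resolution of singularities nor the minimal model program in characteristic $p$. Applied to a generic fiber, the theorem says that a projective fibration with regular total space, relative dimension $n$ and relatively big canonical class has birational relative $r$-canonical map for $p>p_n$ and $r\geq r_n$, whatever the dimension of the base. The proof does not cover the primes $p\leq p_n$, and the constants are not effective, see Section \ref{SecFurther}.

The same methods give a birational form of generic smoothness. Compare with the results of Patakfalvi and Waldron on singularities of general fibers in \cite{PW22}.

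\begin{atheorem}[Theorem \ref{ThmSmooth}]
For every $n\geq 1$ and $v>0$ there is an integer $p(n,v)$ with the following property. Suppose that $X$ is a regular projective $n$-fold over a field $k=H^0(X,\cO_X)$ of characteristic $p>p(n,v)$, and that $0<\vol(K_X)\leq v$. Then $X_{\kb}$ is integral, and it is birational to a smooth projective variety of general type.
\end{atheorem}

We now outline the proof of the Main Theorem. Let $V$ be the normalization of $(X_{\kb})_{\mathrm{red}}$, let $L$ be the pullback of $K_X$, and let $\rho$ be roughly the first multiple for which $|\rho L|$ is birational. We suppose that $\rho$ is very large. As in Tsuji's strategy, we look for a covering family of subvarieties on which $L$ is small, and then lift sections from them. These subvarieties are centers of $F$-purity in $V\times V$ that contain the diagonal. Frobenius roots of ideals give a substitute, at the scale $\rho$, for the differentiation arguments of \cite{EKL95} and \cite{HK03}. It shows that the centers have bounded degree with respect to $\rho L$, and that they are cut out at a cost $\lambda L$ with $\lambda$ much smaller than $\rho$.

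The variety $V$ need not be of general type, so we then descend the family to $X$, one $p$th root of the ground field at a time. There are two possibilities. If the fibers remain geometrically reduced, then they are birationally bounded and of general type, and lifting their pluricanonical forms shows that $L$ cannot be so small on them. Otherwise there is a first step at which they become geometrically non-reduced. At that step the cost of lifting is multiplied by at most $p$, while the canonical degree of the fiber grows by at least $p-1$. Since $\lambda/\rho$ is small, the gain exceeds the cost, and we again have a contradiction.

\section{Preliminaries and notation}

Fields have characteristic $p>0$ unless stated otherwise, and $q=p^e$. Varieties are integral. If $E/F$ is a finitely generated field extension, a \emph{model} of $E/F$ is a normal projective $F$-variety $Y$ with function field $E$. For a Weil divisor $G$ we view $H^0(Y,G)$ as a subspace of $E$. A subspace of $E$ is \emph{birational} if the ratios of its elements generate $E$ over $F$. For subspaces $W,W'\subseteq E$ we write $WW'$ for the additive span of the products. If $G$ is big, then for any divisor $G_0$, any finite set $B\subseteq E$ and all $N\gg0$, there is $\theta\in E^\times$ with $\theta B\subseteq H^0(Y,G_0+NG)$.

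In Sections 2--5, every field is obtained from a finitely generated extension of a perfect field by a separable algebraic extension. In particular it is $F$-finite, and the usual calculus of absolute differential forms applies. On the regular locus of a model $Y$, the sheaf $\Omega_Y=\Omega_{Y/\bF_p}$ is locally free and its determinant is the dualizing sheaf. We write $K_Y=\Div\omega$, where $\omega$ is a non-zero rational form of top degree.

An additive map $\psi$ is \emph{$q^{-1}$-linear} if $\psi(f^qg)=f\psi(g)$. The Cartier operator $\Car$ on top forms gives a $p^{-1}$-linear map $\phi:E\to E$, $\phi(f)=\Car(f\omega)/\omega$. We use the following standard facts, which belong to the dictionary between such maps and divisors, see \cite[Section 3]{Sch09}.
\begin{itemize}
\item[(F1)] Every $q^{-1}$-linear map $E\to E$ has the form $f\mapsto\phi^e(hf)$ with $h\in E$.
\item[(F2)] For every Weil divisor $G$, the map $\phi^e$ sends $H^0(Y,K_Y+qG)$ into $H^0(Y,K_Y+G)$.
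\item[(F3)] If $y\in Y$ is a regular point outside the support of $K_Y$, then $\phi^e$ maps $\cO_{Y,y}$ onto itself, and every $q^{-1}$-linear endomorphism of $\cO_{Y,y}$ is $f\mapsto\phi^e(hf)$ for some $h\in\cO_{Y,y}$.
\item[(F4)] The map $\phi$ extends uniquely to every finite separable extension of $E$.
\end{itemize}

Suppose that $S$ is a regular $F$-finite domain and $\mathfrak a\subseteq S$ is an ideal. The \emph{Frobenius root} $\mathfrak a^{[1/q]}$ is the smallest ideal $J$ with $\mathfrak a\subseteq J^{[q]}$. It is generated by the images of $\mathfrak a$ under the $q^{-1}$-linear endomorphisms of $S$, and its formation commutes with localization, see \cite{BMS08}. For a prime $\fp$ we write $\ord_\fp$ for the order in the regular local ring $S_\fp$. Non-zero elements have order $0$ when $\fp=0$.

\begin{definition}\label{DefCoord}
Suppose that $Y$ is a model of $E/F$ of dimension $m\geq1$. A \emph{projection} on $Y$ is a tuple $z=(z_0,\dots,z_m)$ in $E^\times$ that defines a finite morphism $Y\to\bP^m_F$. We set $H=-\min_i\Div z_i$, an ample globally generated Cartier divisor. For a $\bQ$-divisor $D=\sum d_GG$ we put
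\[
\deg D=D\cdot H^{m-1},\qquad \|D\|=\sum|d_G|\deg G,
\]
with intersection numbers computed over $F$. For a valuation $v$ and a finite set $\Sigma\subseteq E^\times$ we write $v(\Sigma)=\min_{s\in\Sigma}v(s)$. In particular $v(z)=-v(H)$.
\end{definition}

Given a projection, let $Y_i$ be the preimage of the $i$th standard chart. Fix a finite set $B\subseteq E$ that contains, for each $i$, generators of $\cO(Y_i)$ as an $F[z/z_i]$-module. Then
\begin{equation}\label{EqSpan}
\cO(Y_i)\text{ is generated over }\cO(Y_i)^q\text{ by elements }u\,b\,(z/z_i)^I\text{ with }u\in F,\ b\in B,\ |I|\leq mq.
\end{equation}
The next lemma is a simple case of the generation results for adjoint sheaves in \cite{Sch14}.

\begin{lemma}\label{LemNonvanishing}
Suppose that $Y$ has a projection and that $G$ is a Weil divisor with $H^0(Y,lG)\neq0$ for some $l>0$. Then $H^0(Y,K_Y+G+(m+1)H)\neq0$.
\end{lemma}
\begin{proof}
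Since $G+H$ is big, for $q\gg0$ there is $\theta\neq0$ with $\theta B\subseteq H^0(Y,K_Y+q(G+H))$. The elements $\theta ubz^I$ with $u\in F$, $b\in B$ and $|I|=mq$ are sections of $K_Y+q(G+(m+1)H)$. They span $E$ over $E^q$ by \eqref{EqSpan}, so $\phi^e$ is non-zero on one of them. Now apply (F2).
\end{proof}

\section{Relation between a variety and its base changes}

We begin with the behavior of the canonical class under an inseparable extension of constants. Results of this kind are due to Tanaka, Patakfalvi--Waldron and Ji--Waldron, see \cite{Tan18}, \cite{PW22} and \cite{JW21}. We include their foliation argument in the form that we need.

\begin{lemma}\label{LemFoliation}
Suppose that $Y$ is a model of $E/F$, that $F\subseteq F'\subseteq F^{1/p}$, and that $\nu:Y'\to Y$ is the normalization in the compositum $E'=EF'$. Then
\[
\nu^*K_Y\sim K_{Y'}+(p-1)D
\]
for an effective Weil divisor $D$. If $F$ is algebraically closed in $E$, $F'$ is algebraically closed in $E'$, and $D=0$, then $E'=E\otimes_FF'$.
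\end{lemma}
\begin{proof}
Let $\cF$ be the sheaf of derivations of $\cO_{Y'}$ that kill $E$. Its rank $s$ satisfies $[E':E]=p^s$, and the formula for a quotient by a foliation gives $\nu^*K_Y\sim K_{Y'}-(p-1)\det\cF$, see \cite{Eke87}. Since $E'=EF'$, restriction to $F'$ embeds $\cF$ in the trivial bundle $\cO_{Y'}\otimes_{F'}\Der_F(F')$. The maximal minors of this embedding are sections of $-\det\cF$. Let $D$ be the divisor of a non-zero one.

Under the further hypotheses, the ratios of the minors lie in $H^0(Y',\cO_{Y'})=F'$. The image of $\cF$ is then generically $E'\otimes W$ for an $s$-dimensional subspace $W\subseteq\Der_F(F')$. This $W$ consists of the restrictions of the $E$-derivations of $E'$ that preserve $F'$, so it is a restricted Lie algebra. Its field of constants is $F'\cap E=F$. Jacobson's correspondence \cite{Jac44} gives $[F':F]=p^s=[E':E]$.
\end{proof}

\begin{setting}\label{Setting}
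Let $k$ be the separable closure of a finitely generated field of characteristic $p$. Let $X$ be a regular projective $k$-variety of dimension $n\geq1$ such that $L=K_X$ is big. For $0\leq j\leq\infty$ put $k_j=k^{1/p^j}$, so that $k_\infty=\kb$. Let $K_j=k(X)k_j$ and let $X_j$ be the normalization of $X$ in $K_j$. We also write $L$ for its pullback to $X_j$, and we set
\[
R^{(j)}_a=H^0(X_j,aL)\subseteq K_j,\qquad V=X_\infty,\qquad K=K_\infty,\qquad R_a=R_a^{(\infty)}.
\]
Finally, let $r$ be the least positive integer such that $|rL|$ is generically finite on $V$, and set
\[
\rho=2nr+2.
\]
\end{setting}

For $j\gg0$ we have $V=X_j\otimes_{k_j}\kb$. By Lemma \ref{LemFoliation}, for every $j\leq\infty$ we can choose a top form with divisor $K_{X_j}\leq L$. Let $\phi_j$ be the associated map. Applying (F2) with $G=(a+1)L-K_{X_j}$ gives
\begin{equation}\label{EqClosed}
\phi_j^e\big(R^{(j)}_{1+qa}\big)\subseteq R^{(j)}_{1+a}\qquad\text{for all }a\geq0.
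\end{equation}

The following lemma uses Frobenius to separate points, in the manner of \cite{MS14}.

\begin{lemma}\label{LemBirV}
For every $a\geq\rho$, the systems $|K_V+(a-1)L|$ and $|aL|$ on $V$ are birational.
\end{lemma}
\begin{proof}
As $K_V\leq L$, it is enough to treat the first system. Choose $s_0,\dots,s_n\in R_r$ such that the $x_i=s_i/s_0$ are algebraically independent. Let $A$ be the integral closure of $\kb[x]$ in $K$, and let $B$ be a finite set of generators of $A$ as a $\kb[x]$-module. For $N\gg0$ choose $\theta_N\neq0$ with $\theta_NB\subseteq H^0(V,K_V+NL)$. We may take $\theta_{N+r}=s_0\theta_N$. There is then a smooth open set $U_0$, common to $V$ and $\Spec A$ and disjoint from the supports of $L$ and $K_V$, on which $s_0$ and all the $\theta_N$ are units.

Let $J$ be the ideal of a subscheme of $U_0$ of length two. Each $x_i$ satisfies a monic quadratic equation modulo $J$. Hence $\cO_{U_0}/J^{[q]}$ is spanned over $\kb$ by the elements $x^Ib$ with $b\in B$ and all exponents less than $2q$. For $q\gg0$ and $N=q(a-1-2nr)$, the elements $\theta_Ns_0^{2nq}x^Ib$ are sections of $K_V+q(a-1)L$, and they also span this quotient. By (F2) and (F3), $H^0(V,K_V+(a-1)L)$ surjects onto $\cO_{U_0}/J$. So the system separates points and tangent vectors on $U_0$.
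\end{proof}

\begin{proposition}\label{PropBirX}
For every $a\geq\rho$, the system $|aK_X|$ on $X$ is birational. Furthermore, the volume of $L$ on $V$ is at most $\vol(K_X)$.
\end{proposition}
\begin{proof}
Fix $j$ with $V=X_j\otimes_{k_j}\kb$. The ring $A=K_0\otimes_kk_j$ is Artinian, local and Gorenstein, with residue field $K_j$. Duality for the finite map $X_j\to X\otimes_kk_j$ gives a trace from the dualizing sheaf of $X_j$ to $\omega_X\otimes_kk_j$, which at the generic point is the inclusion of the socle of $A$. So there is a generator $\sigma$ of that socle with
\[
\sigma\cdot H^0(X_j,K_{X_j}+(a-1)L)\subseteq H^0(X,aL)\otimes_kk_j\qquad\text{for all }a.
\]
This proves the statement on volumes.

Now let $a\geq\rho$. Let $K'\subseteq K_0$ be the field generated over $k$ by the ratios of elements of $H^0(X,aL)$, and put $A'=K'\otimes_kk_j$. By Lemma \ref{LemBirV}, after rescaling $\sigma$ we have $\sigma\in A'$, and $\sigma x\in A'$ for all $x$ in a set of generators of the field $K_j$ over $k_j$. The $A'$-module $A$ is free of rank $[K_0:K']$ and retracts onto $A'$. Applying a retraction, we find that $\sigma x=\sigma x'$ for some $x'\in A'$. Therefore $A'$ and $A$ have the same residue field, and $\sigma A$ has length one over $A'$. But $\sigma A$ is a direct sum of $[K_0:K']$ copies of $\sigma A'$. Hence $K'=K_0$.
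\end{proof}

It remains to bound $\rho$.

\section{Centers of $F$-purity through the diagonal}

In this section we work on $V$, and tensor products are over $\kb$. Our goal is to construct the following structure.

\begin{definition}\label{DefFibration}
Suppose that $C>0$ is a real number and $\lambda\geq1$ is an integer. In Setting \ref{Setting}, a \emph{$(C,\lambda)$-fibration} consists of a finite separable extension $E$ of $K$ and a subfield $\kb\subseteq F\subseteq E$ with $E=KF$. We require that $E/F$ is separable of transcendence degree $m\geq1$, that $F$ is algebraically closed in $E$, and that:
\begin{itemize}
\item[(a)] $\dim_F(FR_{l\rho})\leq Cl^m$ for all $l\gg0$.
\item[(b)] For all $q\gg0$ there is $\theta\in E^\times$ with $\theta F\subseteq F^qR_{q\lambda}$.
\end{itemize}
\end{definition}

Condition (a) says that $\rho L$ is bounded on the generic fiber. Condition (b) will allow us to lift sections from that fiber at a cost of about $\lambda L$.

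By Lemma \ref{LemBirV} we can fix a smooth affine open set $U\subseteq V$, disjoint from the supports of $L$ and $K_V$, with the following properties. For every $a\geq\rho$ the space $R_a$ contains a unit of $\cO(U)$. The space $R_\rho$ defines an immersion of $U$. It contains a unit $s_0$ and elements $s_1,\dots,s_n$ such that the $x_i=s_i/s_0$ are \'etale coordinates on $U$. We put
\[
S=\cO(U)\otimes K,\qquad \bR_a=R_a\otimes K\subseteq S,
\]
and we let $\fd\subseteq S$ be the kernel of the multiplication map $S\to K$. Thus $S_\fd$ is the local ring of $U\times U$ at the generic point of the diagonal.

\begin{lemma}\label{LemRoots}
Suppose that $f\in\bR_b$ and that $a\geq b/q+(n+1)\rho+1$ is an integer. Then $(f)^{[1/q]}$ is generated by elements of $\bR_a$.
\end{lemma}
\begin{proof}
For any unit $\theta$, the ideal $(f)^{[1/q]}$ is generated by the elements
\begin{equation}\label{EqGenerators}
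(\phi_\infty^e\otimes\sigma)(\theta x^If),
\end{equation}
where the exponents in $I$ are less than $q$ and $\sigma:K\to K$ is $q^{-1}$-linear. The integer $N=1+q(a-1)-b-nq\rho$ is at least $\rho$. Take $\theta$ to be $s_0^{nq}$ times a unit in $R_N$. Then $\theta x^If\in\bR_{1+q(a-1)}$, and \eqref{EqClosed} applies.
\end{proof}

For a prime $\fp\subseteq\fd$, define
\[
\tau(\fp)=\sup\{\rho\ord_\fd(f)/a\ :\ a\geq1,\ f\in\bR_a\setminus\fp\}\in[0,\infty].
\]
The next lemma is our substitute for differentiation.

\begin{lemma}\label{LemDiff}
Suppose that $\tau(\fp)\leq C_0$, and put $C_1=(n+3)C_0+n$. Then every non-zero $f\in\bR_b$ satisfies
\[
\ord_\fd(f)\leq C_1\big(\ord_\fp(f)+b/\rho\big).
\]
\end{lemma}
\begin{proof}
We may assume that $\mu=\ord_\fp(f)>0$. Put $l=\lceil q/\mu\rceil-1$. Since $\ord_\fp(f^l)<q$, the ideal $(f^l)^{[1/q]}$ is not contained in $\fp$. By Lemma \ref{LemRoots} it contains some $g\in\bR_a\setminus\fp$ with $a\leq b/\mu+(n+3)\rho$. On the other hand, a monomial of degree $N$ in a regular system of parameters of $S_\fd$ is divisible by the $q$th power of a monomial of degree at least $N/q-n$. Hence
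\[
\frac lq\ord_\fd(f)-n\leq\ord_\fd(g)\leq C_0\Big(\frac b{\mu\rho}+n+3\Big).
\]
Let $q\to\infty$ and multiply by $\mu$.
\end{proof}

We next produce elements of small degree in the colon ideals of Fedder's criterion \cite{Fed83}. When $J=\fn$, such an element defines a $q^{-1}$-linear map that has $\fn$ as a center of $F$-purity and restricts non-trivially to it, as in \cite[Section 5]{Sch09}. For a related construction of centers, see \cite{CTX15}.

\begin{lemma}\label{LemSocle}
Suppose that $F'$ is a finitely generated extension of $\kb$ and that $(A,\fn)$ is the localization of $\cO(U)\otimes F'$ at a prime. Suppose that $\fn^\mu$ contains a system of parameters $f_1,\dots,f_c\in R_b\otimes F'$, and let $\lambda\geq2nb/\mu+1$ be an integer. If $c=0$, allow any $\lambda\geq1$. Let $J\subseteq A$ be an ideal of colength one or two. Then for all $q\gg0$ there is $f\in R_{q\lambda}\otimes F'$ with
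\[
f\notin J^{[q]}\qquad\text{and}\qquad\fn f\subseteq J^{[q]}.
\]
\end{lemma}
\begin{proof}
If $c=0$, take a unit. Otherwise choose a monomial $f'$ in the $f_i$ of maximal degree $d$ such that $f'\notin J^{[q]}$. Since $\fn^{2nq}\subseteq J^{[q]}$, we have $d\mu<2nq$. As $R_\rho$ defines an immersion of $U$, the ideal $\fn$ has finitely many generators $g_i$ lying in spaces $R_a\otimes F'$. Multiply $f'$ by a monomial in the $g_i$ of maximal degree such that the product is still outside $J^{[q]}$. That degree is bounded independently of $q$, because $(f_1,\dots,f_c)$ contains a power of $\fn$. The product has the two required properties and lies in $R_a\otimes F'$ with $a\leq q(\lambda-1)+O(1)$. Finally, multiply by a unit in $R_{q\lambda-a}$.
\end{proof}

We now come to the main result of the section. Here and below we omit the index of a sequence from the notation, and a \emph{constant} is a number that does not depend on that index.

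\begin{proposition}\label{PropFibration}
Suppose that we have a sequence of $n$-folds as in Setting \ref{Setting} with $p\to\infty$ and $\rho\to\infty$. After passing to a subsequence, there are a constant $C$ and integers $\lambda$ with $\lambda/\rho\to0$ such that every term has a $(C,\lambda)$-fibration.
\end{proposition}
\begin{proof}
\emph{Step 1. We choose the center.} Let $c\geq0$ be maximal with the following property. Along some subsequence, there are integers $b\geq 1$ and elements $f_1,\dots,f_c\in\bR_b\cap\fd$ that generate an ideal of height $c$ in $S_\fd$ and satisfy $\rho\ord_\fd(f_i)/b\to\infty$. Pass to that subsequence. Among the minimal primes of $(f_1,\dots,f_c)$ contained in $\fd$, let $\fp$ be one for which $\tau(\fp)$ is least.

We claim that $\tau(\fp)$ is bounded. If not, then along a subsequence we can choose, for each of these minimal primes, an element $g\in\bR_a$ outside it, in such a way that the least of the ratios $\rho\ord_\fd(g)/a$ tends to infinity. After taking powers, these elements and the $f_i$ have the same degree. A general $K$-linear combination of the elements $g$ avoids all the minimal primes. This contradicts the maximality of $c$.

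So Lemma \ref{LemDiff} applies with a constant $C_1$. If $c>0$, it shows that $\mu=\min_i\ord_\fp(f_i)$ satisfies $\rho\mu/b\to\infty$, and we set $\lambda=\lceil2nb/\mu\rceil+1$. If $c=0$ we set $\lambda=1$. In both cases $\lambda/\rho\to0$. Discarding finitely many terms, we may assume that $\lambda+2<r$. Put $m=n-c$.

\emph{Step 2. We show that $m\geq1$.} Otherwise $\fp=\fd$. Let $J\subseteq S_\fd$ have colength one or two, take $f$ as in Lemma \ref{LemSocle}, and let $\theta\in R_{q+1}$ be a unit. The ideal $(f)^{[1/q]}$ is not contained in $J$, but its product with $\fd$ is. So its image in $S_\fd/J$ is the socle. Since $(x^I\otimes1-1\otimes x^I)f\in J^{[q]}$, this image is generated by the elements \eqref{EqGenerators} with $I=0$. These lie in $\bR_{\lambda+2}$ by \eqref{EqClosed}. Letting $J$ vary, we see that $\bR_{\lambda+2}$ has no base point at the rational point $\fd$ of $V_K$ and separates tangent vectors there. Thus $|(\lambda+2)L|$ is generically finite, which contradicts $\lambda+2<r$.

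\emph{Step 3. We bound the degree of the center.} Apply Lemma \ref{LemSocle} to $A=S_\fp$ and $J=\fn$. We have $f\fn^{[q]}\subseteq f\fn\subseteq\fn^{[q]}$ and $(f)^{[1/q]}=A$, and therefore $(f\fn)^{[1/q]}=\fn$. Now apply Lemma \ref{LemRoots} to the products of $f$ with the fixed generators $g_i$ of $\fn$, for $q\gg0$. It follows that $A$ has a regular system of parameters $u_1,\dots,u_c\in\bR_{(n+3)\rho}$.

Let $h(a)$ be the dimension over $K$ of the image of $\bR_a$ in $S/\fp$. For $l\geq1$ choose a subspace $W\subseteq\bR_{l\rho}$ that maps isomorphically onto the image of $\bR_{l\rho}$. The sum
\[
\sum_{|I|\leq l}u^Is_0^{(n+3)(l-|I|)}W\subseteq\bR_{(n+4)l\rho}
\]
is direct, and its non-zero elements have $\ord_\fp\leq l$, because the associated graded ring of $A$ is a polynomial ring in the $u_i$. By Lemma \ref{LemDiff} they have $\ord_\fd\leq C_1(n+5)l$. Hence
\[
\binom{l+c}c\,h(l\rho)\leq\binom{\lfloor C_1(n+5)l\rfloor+n}n,
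\]
and so $h(l\rho)\leq Cl^m$ for a constant $C$.

\emph{Step 4. We prove separability.} By Step 3, $R_\rho$ identifies $\Spec S/\fp$ with an open subset of a projective $K$-variety of degree at most $m!\,C$. So $S_\fd/\fp S_\fd$ has multiplicity at most $m!\,C$. Let $Z\subseteq U\times U$ be the subvariety defined by $\fp$. The generic fiber of either projection $Z\to U$ is a $K$-variety with a rational point whose local ring is $S_\fd/\fp S_\fd$. If that projection were inseparable, then the base change of the fiber to $K^{1/p}$ would have length at least $p$ at its generic point. This base change does not alter the multiplicity at the rational point, so we would have $p\leq m!\,C$. We may therefore assume that both projections $p_1,p_2:Z\to U$ are separable.

\emph{Step 5. We cut down the base.} After clearing denominators, the $f_i$ lie in $R_b\otimes\cO(U)$. Choose a general closed point $y\in Z$. Near $y$, both projections are smooth, the common zero set of the $f_i$ is $Z$, and the $f_i$ lie in the $\mu$th power of the ideal of $Z$. The map $dp_2$ is injective on the $m$-dimensional kernel of $dp_1$ in $T_yZ$. Choose a smooth locally closed subvariety $P\subseteq U$ of dimension $c$ through $p_2(y)$ that is transverse to the image of this kernel. Let $Z_P$ be the component of $Z\cap(U\times P)$ through $y$. Then $Z_P\to U$ is \'etale at $y$, and $Z_P\to P$ is smooth at $y$.

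Put $E=\kb(Z_P)$ and $F'=\kb(P)$, and let $F$ be the algebraic closure of $F'$ in $E$. Then $E=KF'$, the extensions $E/K$ and $F/F'$ are finite and separable, and $E/F$ is separable of transcendence degree $m$.

Suppose that some elements of $R_a$ are linearly independent over $F$. Then they are independent on the germ of the fiber of $p_2$ at a general point of $Z_P$. This is detected by jets of finite order along the fibers, so it remains true at a general point of $Z$. Hence $\dim_F(FR_a)\leq h(a)$, which proves (a).

For (b), let $(A,\fn)$ be the local ring of $U\times P$ at the generic point of $Z_P$. Lemma \ref{LemSocle} applies to the restrictions of the $f_i$ and gives $f\in R_{q\lambda}\otimes F'$. Since $E/K$ is finite and separable, the map from $A$ to the localization of $E\otimes F'$ at the kernel of multiplication is \'etale with trivial residue extension. That kernel is generated by the elements $u\otimes1-1\otimes u$ with $u\in F'$, so
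\[
A/\fn^{[q]}\cong E\otimes_{F'^q}F'.
\]
The image $\overline f$ of $f$ is non-zero, and $(u\otimes1)\overline f=(1\otimes u)\overline f$ for all $u\in F'$. Choose an $F'^q$-linear map $\sigma:F'\to F'^q$ with $\theta=(1\otimes\sigma)(\overline f)\neq0$. Then
\[
u\theta=(1\otimes\sigma)\big((1\otimes u)\overline f\big)\in F'^qR_{q\lambda}\qquad\text{for all }u\in F'.
\]
As $F=F'F^q$, this proves (b).
\end{proof}

\section{Descending the fibration and lifting sections}

Fix a $(C,\lambda)$-fibration $E/F$. For $0\leq j<\infty$, let $E_j$ be the separable closure of $K_j$ in $E$, and put
\[
F_j=F\cap E_j,\qquad T_a^{(j)}=E_j\cap FR_a.
\]
Then $E_j=E_0k_j$ and $E=E_j\otimes_{K_j}K$. The field $F_j$ is infinite and algebraically closed in $E_j$. We have $E_{j+1}=E_jF_{j+1}$ and $F_{j+1}^p\subseteq F_j$. The $T^{(j)}_a$ are $F_j$-vector spaces, they contain $R_a^{(j)}$, and $T^{(j)}_aT^{(j)}_b\subseteq T^{(j)}_{a+b}$. We call the index $j$ \emph{separable} if $E_j/F_j$ is separable.

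\begin{lemma}\label{LemLevels}
With notation as above, the following hold.
\begin{itemize}
\item[(i)] Every $j\gg0$ is separable.
\item[(ii)] If $j$ is separable, then $F=F_j\kb$ and $E_j=K_0F_j$. Furthermore, $T^{(j)}_\rho$ is birational for $E_j/F_j$, and $\dim_{F_j}T^{(j)}_{l\rho}\leq Cl^m$ for $l\gg0$.
\item[(iii)] For every $j$, every finite set $B\subseteq E_j$ and all $N\gg0$, there is $\theta\in E_j^\times$ with $\theta B\subseteq T_N^{(j)}$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), choose a separating transcendence basis $t$ of $E/F$ and finitely many generators of $E_0/k$. For $j\gg0$, the basis $t$ lies in $E_j$, and the minimal polynomials of the generators over $F(t)$ have coefficients in $F_j(t)$.

For (ii), note that $F/F_j$ is purely inseparable, so $E_j\otimes_{F_j}F\to E$ is injective. The subrings $E_j\otimes_{F_j}F_j\kb$ and $K_0F_j\otimes_{F_j}F$ both map onto $E$. This gives the two equalities. The injectivity also gives the dimension bound, and birationality follows from Proposition \ref{PropBirX}.

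For (iii), since $E=KF$ we can find $a$ and a non-zero $\theta\in FR_a$ with $\theta B\subseteq FR_a$. Replace $\theta$ by a power that lies in $E_j$, and then multiply by non-zero elements of the spaces $R^{(0)}_b$ with $b\geq\rho$.
\end{proof}

\begin{lemma}\label{LemAdjunction}
Suppose that $\pi\in\{1,p\}$ and $F^\pi\subseteq F_j\kb$. Put $\kappa=\pi\lambda+2$. Then for all $q\gg0$ there is a non-zero $q^{-1}$-linear map $\psi:E_j\to E_j$ such that
\[
\psi\big(T^{(j)}_{qa}\big)\subseteq T^{(j)}_{a+\kappa}\qquad\text{for all }a\geq0.
\]
\end{lemma}
\begin{proof}
Choose $i\geq j$ with $V=X_i\otimes_{k_i}\kb$. Since $L$ is big, for some $b$ there is a non-zero $\cO_{X_j}$-linear map from the direct image of $\cO_{X_i}$ to $\cO_{X_j}(bL)$. Together with a $k_i$-linear retraction $\kb\to k_i$, it gives a non-zero $K_j$-linear map $\chi:K\to K_j$ with $\chi(R_a)\subseteq R^{(j)}_{a+b}$ for all $a$. Extend $\chi$ to an $E_j$-linear map $E\to E_j$. Also fix $b'$ such that $R_{b'}$ spans $K$ over $K_j$.

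By Definition \ref{DefFibration}(b) there is $\theta\in E^\times$ with
\[
\theta F\subseteq F^{\pi q}R_{q\pi\lambda}\subseteq F_j^qR_{q\pi\lambda}.
\]
The second inclusion holds because $R_{q\pi\lambda}$ is a $\kb$-vector space. Choose $s\in R_{b'}$ with $\chi(\theta s)\neq0$ and a non-zero $s'\in R^{(0)}_{q+1-b-b'}$. Put $h=s'\chi(\theta s)$. For $w\in T^{(j)}_{qa}$ we have
\[
hw=s'\chi(\theta sw)\in F_j^qR^{(j)}_{1+q(a+\pi\lambda+1)}.
\]
Extend $\phi_j$ to $E_j$ by (F4). By \eqref{EqClosed}, the map $\psi(w)=\phi_j^e(hw)$ has the required property.
\end{proof}

Roughly speaking, the next lemma adds the canonical class of the fiber to a linear system while raising its degree by only $\kappa+1$. Its repeated use in Proposition \ref{PropWidth} is a Frobenius version of the induction in the extension theorems of Siu and P\u{a}un, see \cite{Siu98} and \cite{Pau07}. We write the group $E_j^\times\otimes\bQ$ multiplicatively, and $v$ denotes a divisorial valuation of $E_j/F_j$.

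\begin{lemma}\label{LemStep}
Suppose that $j$ and $\kappa$ are as in Lemma \ref{LemAdjunction}, and that $Y$ is a model of $E_j/F_j$ with a projection $z$. Let $\Gamma\subseteq E_j^\times\otimes\bQ$ and $\Sigma\subseteq T^{(j)}_a\setminus\{0\}$ be non-empty finite sets, and let $d\geq m+1$ be rational. Assume that
\[
v(\Sigma)\leq v(g)+d\,v(z)\qquad\text{for all }g\in\Gamma\text{ and all }v.
\]
Then for every $\epsilon>0$ there are $\gamma\in E_j^\times\otimes\bQ$, rational numbers $\alpha,\beta\in(1-\epsilon,1]$ and a non-empty finite set $\Sigma'\subseteq T^{(j)}_{a+\kappa+1}\setminus\{0\}$ such that
\[
v(\Sigma')\leq v(\gamma)+\alpha\big(v(g)+d\,v(z)\big)-\beta\,v(K_Y)
\]
for all $g\in\Gamma$ and all $v$ centered in the regular locus of $Y$.
\end{lemma}
\begin{proof}
Choose a model on which $\Sigma$ generates a line bundle $\cO(M)$. The ring $\bigoplus_lH^0(lM)$ is a finite module over the graded $F_j$-algebra generated by $\Sigma$. Let $w_1,w_2,\dots$ be finitely many homogeneous module generators, of degrees $l_1,l_2,\dots$. Fix $s\in\Sigma$, and let $B$ be as in \eqref{EqSpan}. Apply Lemma \ref{LemLevels}(iii) to the elements $bw_i/s^{l_i}$ with $b\in B$. For every $N\gg0$ we obtain $\theta\neq0$ with
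\[
\theta b\,H^0(lM)\subseteq T^{(j)}_{N+la}\qquad\text{for all }b\in B\text{ and }l\geq0.
\]

Choose $l_0\geq1$ such that $l_0d\in\bZ$ and each $g^{l_0}$ is represented by an element of $E_j^\times$. For $q\gg0$ put $l=l_0\lfloor q/l_0\rfloor$ and $N=q(a+1)-la\geq q$. By hypothesis, $g^lz^I\in H^0(lM)$ when $|I|=ld$. Therefore
\[
\theta\,u\,b\,g^lz^I\in T^{(j)}_{q(a+1)}
\]
for $b\in B$, $g\in\Gamma$, $|I|=ld$, and $u$ in a basis of $F_j$ over $F_j^q$. Let $\Sigma'$ be the set of non-zero images of these elements under the map $\psi$ of Lemma \ref{LemAdjunction}. By (F1) we can write $\psi(f)=\Car^e(hf\omega)/\omega$, where $K_Y=\Div\omega$ and $h\neq0$.

Suppose that $v$ is centered at a regular point $y\in Y_i$, so that $v(z_i)=v(z)$. Fix $g\in\Gamma$ and put $w=\theta g^lz_i^{ld}$. For large $q$ we have $ld\geq mq$. So by \eqref{EqSpan}, the $\cO_{Y,y}$-module generated by $\Sigma'$ contains $\psi(w\cO_{Y,y})$. Let $f_y$ be a local equation of $K_Y$. By (F3), applied to the form $\omega/f_y$, the fractional ideal $\psi(w\cO_{Y,y})$ is the Frobenius root of $hwf_y^{1-q}$. Its $q$th Frobenius power contains that element, and hence
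\[
q\,v(\Sigma')\leq v(hw)-(q-1)v(K_Y).
\]
This is the assertion, with $\gamma=(h\theta)^{1/q}$, $\alpha=l/q$ and $\beta=1-1/q$.
\end{proof}

We will compare Lemma \ref{LemStep} with the following upper bound. For a non-empty finite set $\Sigma$ of non-zero rational functions on $Y$, put $M_\Sigma=-\min_{s\in\Sigma}\Div s$.

\begin{lemma}\label{LemDegree}
Suppose that $j$ is separable and that $Y$ is a model of $E_j/F_j$ with a projection whose entries lie in $T^{(j)}_{c\rho}$, for an integer $c\geq1$. Then there is $C'$, depending only on $n$, $C$ and $c$, such that every non-empty finite set $\Sigma\subseteq T^{(j)}_a\setminus\{0\}$ satisfies
\[
\deg M_\Sigma\leq C'(1+a/\rho).
\]
\end{lemma}
\begin{proof}
Put $l=\lceil a/\rho\rceil+1$. After multiplying by a non-zero element of $T^{(j)}_{l\rho-a}$, we may assume that $\Sigma\subseteq T^{(j)}_{l\rho}$. The products $sz^It$ with $s\in\Sigma$, $|I|=l$ and $t\in T^{(j)}_\rho$ span a birational subspace of $T^{(j)}_{((c+1)l+1)\rho}$. By Lemma \ref{LemLevels}(ii), the image of the map that it defines has degree at most $m!\,C((c+1)l+1)^m$. On a suitable model over $Y$, this map is a birational morphism given by a divisor $M+lH+N$, where $M$ and $N$ are nef and $M$ pushes forward to $M_\Sigma$. So the degree of the image is at least $ml^{m-1}\deg M_\Sigma$.
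\end{proof}

We can now treat the two possibilities described in the introduction.

\begin{proposition}\label{PropNonreduced}
Suppose that $E_0/F_0$ is not separable. Then
\[
p\leq C''(1+p\lambda/\rho),
\]
where $C''$ depends only on $n$ and $C$. If $F=\kb$, then in fact $p\leq C''(1+\lambda/\rho)$.
\end{proposition}
\begin{proof}
By Lemma \ref{LemLevels}(i), there is an index $j$ that is not separable while $j+1$ is. Then $F^p=F_{j+1}^p\kb\subseteq F_j\kb$. So Lemma \ref{LemAdjunction} applies with $\pi=p$, and with $\pi=1$ if $F=\kb$.

Choose $z_0,\dots,z_m\in R^{(0)}_\rho$ such that the $z_i/z_0$ with $i\geq 1$ are algebraically independent over $F$. Let $Y$ be the normalization of $\bP^m_{F_j}$ in $E_j$, and let $\nu:Y'\to Y$ be the normalization in $E_{j+1}$. We compute degrees on $Y'$ over $F_{j+1}$. By Lemma \ref{LemFoliation}, $\nu^*K_Y\sim K_{Y'}+(p-1)D$ with $D$ effective. If $D$ were zero, then $E_j\otimes_{F_j}F_{j+1}=E_{j+1}$ would be separable over $F_{j+1}$, and $j$ would be separable. So $\deg D\geq1$. Lemma \ref{LemNonvanishing}, applied on $Y'$ with $G=0$, now gives
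\[
\deg\nu^*\big(K_Y+(m+1)H\big)\geq p-1.
\]

Apply Lemma \ref{LemStep} on $Y$ with $\Gamma=\{1\}$, $d=m+1$ and $\Sigma=\{z_0^{m+1},\dots,z_m^{m+1}\}$. Since $Y$ is regular in codimension one, we obtain $\Sigma'\subseteq T^{(j)}_{(m+1)\rho+\pi\lambda+3}$ with
\[
M_{\Sigma'}\geq-\Div\gamma+\alpha(m+1)H+\beta K_Y.
\]
For small $\epsilon$, the pullback of $M_{\Sigma'}$ to $Y'$ therefore has degree at least $p-2$. As $T^{(j)}_a\subseteq T^{(j+1)}_a$, Lemma \ref{LemDegree} on $Y'$ gives $p-2\leq C'(m+5+\pi\lambda/\rho)$.
\end{proof}

For a smooth model $Y$ with a projection and a rational number $t>0$, define
\[
w_Y(t)=\sup\big\{\|D_1-D_2\|\ :\ D_1,D_2\geq0,\ D_1\sim_\bQ D_2\sim_\bQ K_Y+tH\big\}.
\]

\begin{proposition}\label{PropWidth}
Suppose that $E_0/F_0$ has a smooth model $Y$ with a projection whose entries lie in $T^{(0)}_{c\rho}$. Then $K_Y$ is big, and for all rational $t>0$ we have
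\[
w_Y(t)\leq2C'\Big(ct+\frac{\lambda+3}\rho\Big),
\]
where $C'$ is as in Lemma \ref{LemDegree}.
\end{proposition}
\begin{proof}
The index $0$ is separable because $Y$ is smooth. Since $E_0/K_0$ is finite and separable, absolute pluricanonical forms on $X$ pull back injectively to rational ones on $Y$. The rational map $Y\dashrightarrow X$ is defined in codimension one and $X$ is regular, so the pullbacks of regular forms are regular. As $E_0=K_0F_0$, it follows that $K_Y$ is big.

By Lemma \ref{LemLevels}(ii), we may use Lemma \ref{LemStep} with $j=0$ and $\kappa=\lambda+2$. Its conclusion now holds for all $v$. Write $D_i=\Div\eta_i+K_Y+tH$ with $\eta_i\in E_0^\times\otimes\bQ$. Then
\[
-v(K_Y)\leq v(\eta_i)-t\,v(z)\qquad\text{for all }v.
\]
So if the hypothesis of Lemma \ref{LemStep} holds for $(g_1,g_2,d,a)$, with $\Gamma=\{g_1,g_2\}$, then the same inequality holds, with $\Sigma'$ in place of $\Sigma$, for
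\[
\big(\gamma g_1^\alpha\eta_1^\beta,\ \gamma g_2^\alpha\eta_2^\beta,\ \alpha d-\beta t,\ a+\lambda+3\big).
\]

Fix $N\geq2$ and put $d_0=\lceil m+2+Nt\rceil$. Start with $g_1=g_2=1$, $d=d_0$ and $\Sigma=\{z_0^{d_0},\dots,z_m^{d_0}\}\subseteq T^{(0)}_{d_0c\rho}$. If $\epsilon$ is small enough, we can repeat this operation $N$ times while keeping $d\geq m+1$, and at the end $g_1/g_2=(\eta_1/\eta_2)^x$ with $x\geq N-1$. The final set $\Sigma$ lies in $T^{(0)}_a$ with $a=d_0c\rho+N(\lambda+3)$. The two divisors
\[
\Div g_i+d\Div z_0+M_\Sigma\qquad(i=1,2)
\]
are effective of degree $\deg M_\Sigma$, and their difference is $x(D_1-D_2)$. By Lemma \ref{LemDegree},
\[
(N-1)\|D_1-D_2\|\leq2C'\big(1+d_0c+N(\lambda+3)/\rho\big).
\]
Divide by $N$ and let $N\to\infty$.
\end{proof}

\section{Application to pluricanonical maps}

Suppose that $A$ is a finitely generated domain of characteristic zero over $\bZ$. We call a sequence of homomorphisms from $A$ to fields \emph{generic} if each non-zero element of $A$ has non-zero image under all but finitely many of them. A property of the fibers of a family that holds over a dense open subset of $\Spec A$ then holds for almost all terms of the sequence.

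\begin{lemma}\label{LemModels}
Suppose that we have a sequence of $(C,\lambda)$-fibrations of $n$-folds with $C$ constant, $p\to\infty$ and $E_0/F_0$ separable. After passing to a subsequence, there are a ring $A$ as above, a generic sequence of homomorphisms $A\to F_0$, a smooth projective family $\cY\to\Spec A$ with geometrically integral fibers, and a finite morphism $\cY\to\bP^m_A$ with the following property. Each $\cY\otimes_AF_0$ is a model of $E_0/F_0$, and the induced projection can be chosen with entries in $T^{(0)}_{c\rho}$ for a constant $c$.
\end{lemma}
\begin{proof}
By Lemma \ref{LemLevels}(ii), $T^{(0)}_\rho$ defines a birational map onto a geometrically integral variety of degree at most $m!\,C$. Since $F_0$ is infinite, $m+2$ general elements of $T^{(0)}_\rho$ define a birational map onto a hypersurface in $\bP^{m+1}_{F_0}$ of bounded degree. We may assume that $m$ and this degree are constant.

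The coefficients of the equations define homomorphisms from a fixed polynomial ring over $\bZ$ to the fields $F_0$. That ring is countable. So by a diagonal argument we may assume that each of its elements is either killed by almost all of the homomorphisms or killed by only finitely many. The elements of the first kind form a prime ideal, which is finitely generated. Let $A$ be the quotient. It has characteristic zero because $p\to\infty$.

Geometric integrality is a constructible condition, so the generic fiber of the resulting hypersurface over $A$ is geometrically integral. By \cite{Hir64} it is birational to a smooth projective variety. Choose a finite morphism from that variety to $\bP^m$, and express it by forms of some degree $c$ on $\bP^{m+1}$. These data spread out after inverting an element of $A$.
\end{proof}

The next argument is related to Nakayama's description of divisors of numerical dimension zero, see \cite{Nak04}.

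\begin{lemma}\label{LemGap}
Suppose that $\cY\to\Spec A$ is smooth and projective, with geometrically integral fibers of dimension $m\geq1$ and a finite morphism to $\bP^m_A$. Let $Y_1,Y_2,\dots$ be its base changes along a generic sequence, and suppose that every $K_{Y_i}$ is big. Then there is no $C_2$ such that
\[
\limsup_{i\to\infty}w_{Y_i}(t)\leq C_2t\qquad\text{for all rational }t>0.
\]
\end{lemma}
\begin{proof}
Suppose that $C_2$ exists, and let $Y$ be the generic fiber. By Lemma \ref{LemNonvanishing}, the divisor $(l+1)K_{Y_i}+(m+1)H$ has a section for all $i$ and all $l\geq0$. By semicontinuity the same holds on $Y$. So $K_Y+tH$ is $\bQ$-linearly equivalent to an effective divisor for every rational $t>0$. Effective divisors on $Y$ without common components specialize to such divisors, of the same degrees, on almost all $Y_i$. Hence $w_Y(t)\leq C_2t$.

Choose effective divisors $D_l\sim_\bQ K_Y+2^{-l}H$ and $H_0\sim H$. Comparing $D_l$ with $D_{l+1}+2^{-l-1}H_0$ gives $\|D_l-D_{l+1}\|=O(2^{-l})$. So the $D_l$ converge in this norm to a countable sum $\sum a_GG$ with $a_G>0$. The norm of an effective class in $N^1(Y)_{\mathbb R}$ is bounded by a fixed multiple of its degree, and therefore
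\[
[K_Y]=\sum a_G[G].
\]
A linear form that is non-negative on all the $[G]$ and vanishes on this sum must vanish on all the $[G]$. So $[K_Y]$ lies in the relative interior of the convex cone that they generate, and in particular it is a finite non-negative combination of them. Since all these classes are rational, $K_Y\equiv N$ for an effective $\bQ$-divisor $N$.

For almost all $i$ we then have $K_{Y_i}\equiv N_i$, where $N_i$ is the specialization of $N$. There is $a>0$, independent of $i$, such that all non-zero coefficients of $N_i$ are at least $a$. Fix $t$, and then $i$, with $w_{Y_i}(t)<a/2$. As $K_{Y_i}+tH-N_i$ is ample, some effective divisor $\bQ$-linearly equivalent to $K_{Y_i}+tH$ contains $N_i$. So every such divisor has coefficient at least $a/2$ along each component of $N_i$. Since $H$ is globally generated, the same is true of every effective divisor $\bQ$-linearly equivalent to $K_{Y_i}$. For a small rational $\epsilon>0$ we conclude that
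\[
\vol(K_{Y_i})=\vol(K_{Y_i}-\epsilon N_i)=(1-\epsilon)^m\vol(K_{Y_i}).
\]
This contradicts the bigness of $K_{Y_i}$.
\end{proof}

We are now ready to prove the results stated in the introduction.

\begin{theorem}\label{ThmMain}
For every $n\geq1$ there are $r_n$ and $p_n$ such that $|aK_X|$ is birational for all $a\geq r_n$ and all regular projective $n$-folds $X$ with $K_X$ big over fields of characteristic $p>p_n$.
\end{theorem}
\begin{proof}
Any such $X$ is the base change of a variety over a finitely generated field. That variety is regular by faithfully flat descent, and its canonical class is big. Its base change to the separable closure is a disjoint union of varieties as in Setting \ref{Setting}. The dualizing sheaf and the spaces of sections commute with field extensions. So it is enough to treat Setting \ref{Setting}, and by Proposition \ref{PropBirX} it is enough to bound $\rho$ when $p$ is large.

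If this is impossible, there is a sequence with $p\to\infty$ and $\rho\to\infty$. By Proposition \ref{PropFibration} we may assume that its terms have $(C,\lambda)$-fibrations with $C$ constant and $\lambda/\rho\to0$. The inequality $p\leq C''(1+p\lambda/\rho)$ fails for almost all terms, so $E_0/F_0$ is separable for almost all terms by Proposition \ref{PropNonreduced}. Take the smooth models $Y_i$ of Lemma \ref{LemModels}. By Proposition \ref{PropWidth}, each $K_{Y_i}$ is big and $\limsup_iw_{Y_i}(t)\leq2C'ct$ for all rational $t>0$. This contradicts Lemma \ref{LemGap}.
\end{proof}

\begin{theorem}\label{ThmSmooth}
For every $n\geq1$ and $v>0$ there is $p(n,v)$ with the following property. If $X$ is a regular projective $n$-fold over a field $k=H^0(X,\cO_X)$ of characteristic $p>p(n,v)$ and $0<\vol(K_X)\leq v$, then $X_{\kb}$ is integral and birational to a smooth projective variety of general type.
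\end{theorem}
\begin{proof}
As before we reduce to Setting \ref{Setting}, now with $k=H^0(X,\cO_X)$. Suppose that there is a sequence of counterexamples with $p\to\infty$. The integer $\rho$ is bounded by Theorem \ref{ThmMain}, and the volume of $L$ on $V$ is bounded by Proposition \ref{PropBirX}. Thus $E=K$ and $F=\kb$ form a $(C,1)$-fibration for a constant $C$. Here $E_0=k(X)$ and $F_0=k$. By the last assertion of Proposition \ref{PropNonreduced}, $k(X)/k$ is separable for almost all terms, and then $X_{\kb}$ is integral. By Lemma \ref{LemModels} and Proposition \ref{PropWidth}, along a subsequence $k(X)/k$ has a smooth model of general type. This is a contradiction.
\end{proof}

\section{Further remarks and questions}\label{SecFurther}

\begin{remark}
For $p>p_n$, Theorem \ref{ThmMain} gives $\vol(K_X)\geq r_n^{-n}$. In Setting \ref{Setting} it gives the same lower bound for the volume of $L$ on $V$, because $|r_nL|$ is generically finite there. So the bound does not rely on the multiplicity of $X_{\kb}$.
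\end{remark}

\begin{remark}
We used that $p$ is large in three places. In Step 4 of Proposition \ref{PropFibration}, it turns a bound on multiplicity into separability. In the application of Proposition \ref{PropNonreduced}, it makes the gain of $p-1$ exceed a fixed constant. In Lemma \ref{LemModels}, it lets us resolve a bounded family in characteristic zero. Since the proof passes to subsequences, it does not give values for $r_n$ or $p_n$.
\end{remark}

\begin{question}
Does the Main Theorem hold for the finitely many primes $p\leq p_n$, with a bound that is still independent of the degree of imperfection of the ground field?
\end{question}

\end{document}
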